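# Large deviations of lacunary sums with transcendental ratio: the exact rate function and a phase transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $a_k$ be positive integers whose ratios $a_{k+1}/a_k$ tend to a transcendental number $\eta>1$. Aistleitner, Gantert, Kabluchko, Prochno and Ramanan conjectured that $\frac1n\sum_{k\le n}\cos(2\pi a_kx)$ has the same large deviation rate function as an average of independent variables. We settle this problem for every transcendental $\eta$. The conjecture holds on an explicit interval $[-t_c,t_c]$. Above $t_c$ there is a first-order phase transition: the rate function is affine and depends only on $\eta$. Below $-t_c$ the decay rate depends on the arithmetic of the sequence. The proof rests on a new bound for the number of integer polynomials that are exponentially small at an arbitrary transcendental number. This bound also shows that Bernoulli convolutions have full $L^q$ dimension for all $q>1$ and all transcendental parameters in $(1/2,1)$.

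## 1. Introduction

Let $(a_k)$ be a sequence of positive integers. We regard
$$S_n(x)=\sum_{k=1}^n\cos(2\pi a_kx)$$
as a random variable on $\mathbb T=\mathbb R/\mathbb Z$ with Lebesgue measure $\mathbb P$. If the summands were independent, $S_n/n$ would satisfy a large deviation principle (LDP) with rate function
$$\widetilde I(t)=\sup_\theta\,(\theta t-\Lambda(\theta)),\qquad \Lambda(\theta)=\log\int_{\mathbb T}e^{\theta\cos 2\pi x}\,dx .$$

### Previous results

Prochno and Strzelecka [PS] asked at what scale a lacunary sum stops behaving like an independent sum. They proved moderate deviation principles for sequences with integer ratios or with ratios tending to infinity. Aistleitner, Frühwirth, Hauke and Manskova [AFHM] then proved that $S_n$ has Gaussian moderate deviations at all scales between $\sqrt n$ and $n$, for every Hadamard lacunary sequence. The transition therefore takes place at the large deviation scale.

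At that scale, Aistleitner, Gantert, Kabluchko, Prochno and Ramanan [AGKPR] proved the LDP with rate $\widetilde I$ when $a_{k+1}/a_k\to\infty$, and with a different rate when $a_k=q^k$ for an integer $q\ge2$. See [FJP] for other periodic functions. It was conjectured in [AGKPR] that the rate is $\widetilde I$ whenever $a_{k+1}/a_k$ has a transcendental limit.

The best result towards this conjecture is due to Aistleitner, Kabluchko and Prochno [AKP]. They showed that each fixed cumulant of $S_n$ differs from the independent one by $O(1)$, and restated the conjecture as their Problem 3. To my knowledge, the rate had not been determined at any point $0<|t|<1$.

### New results

Fix $\eta>1$. The function $\theta-\Lambda(\theta)$ increases strictly from $0$ to $\infty$ on $[0,\infty)$. Define $\theta_c>0$ and $t_c\in(0,1)$ by
$$\theta_c-\Lambda(\theta_c)=\log\eta,\qquad t_c=\Lambda'(\theta_c),$$
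and put
$$I_\eta(t)=\begin{cases}\widetilde I(t),&|t|\le t_c,\\ \log\eta-\theta_c(1-|t|),&t_c\le |t|\le1,\\ \infty,&|t|>1.\end{cases}$$
Then $I_\eta(t)<\widetilde I(t)$ for $t_c<|t|\le1$. For $\eta=e$ one finds $t_c\approx0.595$.

**Theorem 1.** *Let $a_k$ be positive integers with $a_{k+1}/a_k\to\eta$, where $\eta>1$ is transcendental.*

*(i) For every $\theta\ge-\theta_c$,*
$$\lim_{n\to\infty}\frac1n\log\mathbb E e^{\theta S_n}=\max\{\Lambda(\theta),\ \theta-\log\eta\}.$$

*(ii) For every closed $F\subset\mathbb R$ and every open $O\subset\mathbb R$,*
$$\limsup_{n}\frac1n\log\mathbb P\Big(\frac{S_n}n\in F\Big)\le-\inf_FI_\eta,\qquad \liminf_{n}\frac1n\log\mathbb P\Big(\frac{S_n}n\in O\Big)\ge-\inf_{O\cap[-t_c,\infty)}I_\eta .$$

*(iii) The cutoff $-t_c$ is sharp. If all $a_k$ are odd, the full LDP holds with rate $I_\eta$. On the other hand, there is an integer sequence $a_k\sim\eta^k$ with*
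$$\limsup_n\frac1n\log\mathbb P(S_n\le-tn)<-I_\eta(t)\qquad\text{for all }t\in(t_c,1).$$

In particular, $\mathbb P(S_n\ge tn)=e^{-nI_\eta(t)+o(n)}$ for all $0\le t<1$.

It is easy to see that the conjecture must fail near $t=1$. The interval $|x|\le\varepsilon/a_n$ shows that the rate there is at most $\log\eta$, whereas $\widetilde I(t)\to\infty$. (For the same reason, Theorem D of [AGKPR], as stated in the arXiv version, cannot hold near $t=1$. We do not use it.) The content of Theorem 1 is that small values of $x$ account for the entire departure from independence in the upper tail.

We also treat general functions. For continuous $f:\mathbb T\to\mathbb R$ put
$$\Lambda_f(\theta)=\log\int_{\mathbb T}e^{\theta f},\qquad \Lambda_{f,n}(\theta)=\frac1n\log\int_{\mathbb T}\exp\Big(\theta\sum_{k\le n}f(a_kx)\Big)dx .$$

**Theorem 2.** *Let $(a_k)$ be as in Theorem 1.*

*(a) For all real $\theta$, $\ \limsup_n\Lambda_{f,n}(\theta)\le\max\{\Lambda_f(\theta),\ \max(\theta f)-\log\eta\}$.*

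*(b) If $f$ has nonnegative Fourier coefficients and $\theta\ge0$, the limit exists and equals this bound.*

*(c) If $f$ has an absolutely convergent Fourier series, then $\Lambda_{f,n}\to\Lambda_f$ on a neighbourhood of $0$ depending only on $f$ and $\eta$.*

Both theorems follow from a sharp estimate for Riesz-type products.

**Theorem 3.** *Let $a_k>0$ be real numbers with $a_{k+1}/a_k\to\eta$, where $\eta>1$ is transcendental. Let $g:\mathbb T\to[0,\infty)$ be continuous, and let $A>\max\{\int g,\ \eta^{-1}\max g\}$. There is a constant $C$ such that*
$$\frac1{|J|}\int_J\prod_{k=m}^ng(a_kx+y_k)\,dx\le CA^{n-m}$$
*for all $1\le m\le n$, all phases $y_k\in\mathbb T$, and all intervals $J\subset\mathbb R$ of finite length $|J|\ge1/a_m$.*

Neither term of the maximum can be lowered. For the first, average over the phases. For the second, put all phases at a maximum point of $g$ and consider $x$ near $0$.

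Our arithmetic input is the following result. Let $\mathcal P_{n,D}$ be the set of integer polynomials of degree less than $n$ with coefficients in $[-D,D]$.

**Theorem 4.** *Let $\lambda\in(0,1)$ be transcendental, $D\ge1$ and $\delta>0$. There is $R>0$ such that, for infinitely many $n$,*
$$\#\{P\in\mathcal P_{n,D}:|P(\lambda)|\le e^{-Rn}\}\le e^{\delta n}.$$

Classical root separation gives such a statement only at scale $e^{-Cn\log n}$. Theorem 4 can replace the exponential separation hypothesis of Hochman [Ho] and Shmerkin [Sh], with the following consequence. Recall that for $q>1$ the $L^q$ dimension of a probability measure $\nu$ is
$$\dim_q\nu=\liminf_{m\to\infty}\frac{-\log_2\sum_J\nu(J)^q}{(q-1)m},$$
where $J$ runs over the dyadic intervals of length $2^{-m}$.

**Corollary 5.** *Let $\lambda\in(0,1)$ be transcendental. Let $\xi_k$ be i.i.d. with a finitely supported law $(p_j)$ on $\mathbb Z$, and let $\nu$ be the law of $\sum_{k\ge0}\xi_k\lambda^k$. Then, for all $q>1$,*
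$$\dim_q\nu=\min\Big\{1,\ \frac{\log\sum_jp_j^q}{(q-1)\log\lambda}\Big\}.$$
*In particular, Bernoulli convolutions with transcendental $\lambda\in(1/2,1)$ have $L^q$ dimension $1$ for all $q>1$.*

Shmerkin [Sh] proved this formula under exponential separation. Varjú [Va] proved that Bernoulli convolutions with transcendental $\lambda\in(1/2,1)$ have Hausdorff dimension $1$, which is implied by Corollary 5. The recent preprint [OAI] announces a formula for all self-similar measures on the line, also for Hausdorff dimension.

Apart from standard tools, Theorems 1–4 use one deep external result, the covering radius bound for stable lattices quoted in Lemma 6. Sections 2–4 prove Theorems 4 and 3. Section 5 proves Theorems 1 and 2, and Section 6 proves Corollary 5. We write $e(x)=e^{2\pi ix}$.

## 2. Small values of integer polynomials

### 2.1 Lattices

For a Euclidean lattice $L$, let $\det L$ be its covolume in its real span, with $\det\{0\}=1$. Sublattices $K,L$ of a common lattice satisfy the standard inequality
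$$\det(K+L)\det(K\cap L)\le\det K\,\det L.\tag{2.1}$$
It holds because the isomorphism $L/(K\cap L)\to(K+L)/K$ contracts the quotient metrics.

**Lemma 6.** *There is an absolute constant $c_0$ with the following property. If $L$ has rank $n$ and $\det K\ge e^{t\operatorname{rk}K}$ for every sublattice $K$, then for every $B>0$,*
$$\#\{v\in L:|v|^2\le Bn\}\le\exp\big((\pi B+c_0)e^{-t}n\big).$$

*Proof.* Put $\rho_s(L)=\sum_{v\in L}e^{-\pi|v|^2/s^2}$. A lattice is *stable* if its determinant is $1$ and all its sublattices have determinant at least $1$. We use three known facts.

- The dual of a stable lattice is stable [RS, §2].
- Every lattice $L$ has a filtration by primitive sublattices with successive quotients $\alpha_iL_i$, where the $L_i$ are stable and $\alpha_1<\alpha_2<\cdots$. Moreover, $\rho_s(L)\le\prod_i\rho_s(\alpha_iL_i)$ [RS, §2].
- A stable lattice of rank $n$ has covering radius at most $C\sqrt n$, with $C$ absolute. Regev and Stephens-Davidowitz [RS, §6] deduced this from the slicing conjecture, which was proved by Klartag and Lehec [KL].

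First let $L$ be stable, and let $V$ be the Voronoi cell of its dual $L^*$. The set $V$ is symmetric, has volume $1$, and lies in the ball of radius $C\sqrt n$. Jensen's inequality gives
$$s^{-n}=\sum_{w\in L^*}\int_Ve^{-\pi s^2|w+x|^2}dx\ge\rho_{1/s}(L^*)\,e^{-\pi C^2s^2n}.$$
By Poisson summation, $\rho_s(L)=s^n\rho_{1/s}(L^*)\le e^{c_0s^2n}$ with $c_0=\pi C^2$.

For the lattice in the statement, all $\alpha_i\ge e^t$, so $\rho_s(L)\le\exp(c_0s^2e^{-2t}n)$. The number of points to be counted is at most $e^{\pi Bn/s^2}\rho_s(L)$. Take $s^2=e^t$. ∎

### 2.2 Tame polynomials

Fix $\lambda\in(0,1)$. Let $\|P\|$ be the Euclidean norm of the coefficient vector of $P$, and let $M(P)=\exp\int_0^1\log|P(e(x))|\,dx$ be its Mahler measure. Recall that $M$ is multiplicative, that $M(P)\le\|P\|$, and that $|P(\lambda)|\le2^{\deg P}M(P)$. Also $M(P)\ge1$ if $P$ is monic or is a nonzero integer polynomial.

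For $0\ne G\in\mathbb R[X]$, let $H_m(G)$ be the volume of the parallelepiped spanned by $G,XG,\dots,X^{m-1}G$, with $H_0=1$. The ratio
$$H_{m+1}(G)/H_m(G)=\min\{\|QG\|:Q\in\mathbb R[X]\text{ monic of degree }m\}$$
is at least $M(G)$. It is nonincreasing in $m$, as one sees by replacing $Q$ with $XQ$. Hence $H_m(G)^{1/m}$ is nonincreasing and at least $M(G)$. If $M(G)\ge1$, then $H_m(G)$ is nondecreasing.

Call a primitive polynomial $G\in\mathbb Z[X]$ **$(N,t)$-tame** if
$$\deg G\le N\quad\text{and}\quad H_N(G)\le e^{tN}.$$
Such a $G$ has $M(G)\le e^t$, and it is $(N',t)$-tame for all $N'\ge N$.

For $T>0$, give $\mathbb R[X]$ the Euclidean norm
$$\|P\|_T^2=\|P\|^2+T^2P(\lambda)^2,$$
and write $\det_T$ for the corresponding determinant. Every finitely generated subgroup of $\mathbb Z[X]$ has $\det_T\ge1$.

For $0\ne G\in\mathbb Z[X]$ and $m\ge1$, let $\langle G\rangle_m$ be the group generated by $G,\dots,X^{m-1}G$. Computing its Gram determinant in the real basis $G,(X-\lambda)G,\dots,X^{m-2}(X-\lambda)G$ gives
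$$(\det\nolimits_T\langle G\rangle_m)^2=H_m(G)^2+T^2G(\lambda)^2H_{m-1}((X-\lambda)G)^2 .$$
Multiplication by $X-\lambda$ preserves $M$ and has operator norm at most $2$. Thus $1\le H_{m-1}((X-\lambda)G)\le2^{m-1}H_m(G)$, and
$$\max\{H_m(G),\,T|G(\lambda)|\}\le\det\nolimits_T\langle G\rangle_m\le H_m(G)\big(1+2^{m-1}T|G(\lambda)|\big).\tag{2.2}$$

Greatest common divisors are taken in $\mathbb Q[X]$ and normalised to be primitive. If $G=\gcd(P_1,P_2)$ and $\deg P_2\le\deg P_1\le N$, then
$$\langle P_1\rangle_N+\langle P_2\rangle_N\ \text{ is a subgroup of finite index in }\ \langle G\rangle_{N+\deg P_1-\deg G}.\tag{2.3}$$
The inclusion follows from Gauss's lemma. Conversely, a multiple of $G$ of degree less than $N+\deg P_1$ can be written over $\mathbb Q$ as $UP_1+VP_2$ with $\deg V<\deg P_1$, and then $\deg U<N$.

**Lemma 7.** *Given $D$ and $\delta$, there is $t>0$ such that the following holds for all $n$ and $T$. If more than $e^{\delta n}$ elements of $\mathcal P_{n,D}$ satisfy $|P(\lambda)|\le1/T$, then some $(2n,t)$-tame $G$ satisfies $|G(\lambda)|\le e^{2tn}/T$.*

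*Proof.* Choose $t>0$ with $(\pi(D^2+1)+c_0)e^{-t}\le\delta$, and put
$$\phi(K)=\log\det\nolimits_TK-t\operatorname{rk}K.$$
The given polynomials have $\|P\|_T^2\le(D^2+1)n$. By Lemma 6, some subgroup of $\langle1\rangle_n$ has $\phi<0$. A lattice has only finitely many sublattices of bounded determinant, so we may choose $L\subset\langle1\rangle_n$ minimising $\phi$.

For every finitely generated $K\subset\mathbb Z[X]$, (2.1) and minimality give
$$\phi(L+K)\le\phi(K)+\phi(L)-\phi(L\cap K)\le\phi(K).$$
Also $\phi(XK)\le\phi(K)$, because multiplication by $X$ is injective and contracts $\|\cdot\|_T$. Put $L_N=L+XL+\dots+X^{N-1}L$. Since $L_{N+1}=L+XL_N$, induction gives $\phi(L_N)<0$ for all $N\ge1$.

Let $G$ be the gcd of all elements of $L$. Choose $P_1\in L$ of maximal degree, and then a nonzero $P_2\in L$ with $\gcd(P_1,P_2)=G$. This is possible because $P_2$ only has to avoid finitely many proper subspaces of $\mathbb QL$.

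Take $N=2n-\deg P_1+\deg G$. By (2.3), $L_N$ is a subgroup of finite index in $\langle G\rangle_{2n}$. Hence $\det_T\langle G\rangle_{2n}\le e^{2tn}$, and (2.2) completes the proof. ∎

**Lemma 8.** *If $A$ and $B$ are $(N,t)$-tame, then $G=\gcd(A,B)$ is $(N,2t+2)$-tame and*
$$|G(\lambda)|\le e^{(2t+2)N}\max\{|A(\lambda)|,|B(\lambda)|\}.$$

*Proof.* Take any $T>0$ with $T|A(\lambda)|\le1$ and $T|B(\lambda)|\le1$. By (2.3), (2.1) and (2.2), there is $m\ge N$ with
$$\det\nolimits_T\langle G\rangle_m\le\det\nolimits_T\langle A\rangle_N\,\det\nolimits_T\langle B\rangle_N\le4^Ne^{2tN}.$$
Now apply the lower bound in (2.2). ∎

**Lemma 9.** *There is an absolute constant $c_1>0$ such that, if $G$ and $B$ are $(N,t)$-tame and $G$ divides $B$, then $B/G$ is $(N,8t+c_1)$-tame.*

*Proof.* Let $\Omega$ be a rotated copy of the $2N$-th roots of unity. The average of $\sum_{z\in\Omega}\log|G(z)|$ over all rotations is $2N\log M(G)\ge0$. Fix a rotation for which this sum is nonnegative.

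Define a circulant matrix on $\Omega$ by $K(z,z)=\log2N$ and $K(z,z')=-\log|z-z'|$ for $z\ne z'$. Since $\prod_{z'\ne z}|z-z'|=2N$, the matrix $K$ annihilates constants. Hence the energy $\mathcal E(S)=\langle K1_S,1_S\rangle$ satisfies $\mathcal E(S)=\mathcal E(\Omega\setminus S)$.

Let $0\ne P\in\mathbb Z[X]$ have degree at most $N$, and let $m\le2N$. By the Cauchy–Binet and Vandermonde formulas,
$$\sum_{S\subset\Omega,\ |S|=m}e^{-\mathcal E(S)}\prod_{z\in S}|P(z)|^2\tag{2.4}$$
is the Gram determinant of $P,\dots,X^{m-1}P$ for the uniform probability measure on $\Omega$. The associated squared norm equals $\|\cdot\|^2$ on polynomials of degree less than $2N$, and it is at most $2\|\cdot\|^2$ in degree less than $4N$. So (2.4) equals $H_N(P)^2$ when $m=N$, and it is always at most $2^mH_m(P)^2$.

If $P$ is $(N,t)$-tame, then $H_m(P)\le H_{2N}(P)\le e^{2tN}$. Therefore
$$\sum_{z\in S}\log|P(z)|^2\le\mathcal E(S)+(4t+2)N\qquad\text{for all }S\subset\Omega.\tag{2.5}$$

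We now halve the coefficient of $\mathcal E$. Go once around the circle and put the points of $S$ alternately into $S_1$ and $S_2$. Let $u=1_{S_1}-1_{S_2}$. The partial sums of $u$ lie in $\{0,1\}$, so $u$ minus its mean is the cyclic difference sequence of a vector with entries in $[-1,1]$. Summation by parts gives
$$\langle Ku,u\rangle\le2N\sum_{j\bmod 2N}|k_{j+1}-2k_j+k_{j-1}|,$$
where $k_0=\log2N$ and $k_j=-\log|2\sin(\pi j/2N)|$ for $j\not\equiv0$. The terms with $|j|\le1$ are $O(1)$. Those with $2\le|j|\le N$ are $O(j^{-2})$, by differentiating twice. Thus $\langle Ku,u\rangle\le CN$ with $C$ absolute.

The parallelogram law gives $\mathcal E(S_1)+\mathcal E(S_2)\le\frac12\mathcal E(S)+\frac12CN$. Applying (2.5) to $S_1$ and $S_2$, we obtain
$$\sum_{z\in S}\log|P(z)|^2\le\tfrac12\mathcal E(S)+(8t+C')N .$$
Use this for $B$ on $S$ and for $G$ on $\Omega\setminus S$. By the choice of $\Omega$,
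$$\sum_{S}\log|B/G|^2\le\sum_S\log|B|^2+\sum_{\Omega\setminus S}\log|G|^2\le\mathcal E(S)+2(8t+C')N .$$
Now (2.4) with $P=B/G$ and $m=N$ gives $H_N(B/G)^2\le4^Ne^{2(8t+C')N}$. ∎

### 2.3 Proof of Theorem 4

The argument is modelled on Gelfond's transcendence criterion. Suppose the theorem fails for some $D$ and $\delta$. Lemma 7 with $n=\lfloor N/2\rfloor$ gives a fixed $t$ with the following property:

> (∗) For every $R$ and all sufficiently large $N$, some $(N,t)$-tame $G$ has $|G(\lambda)|\le e^{-RN}$.

Put $r=\frac12\min\{\lambda,1-\lambda\}$. If $0\ne G\in\mathbb Z[X]$ has degree at most $N$ and $|G(\lambda)|<r^N$, then $G$ has a root $z$ with $|z-\lambda|<r$. Since $0<|z|<\lambda+r$, passing to the reciprocal polynomial shows that
$$M(G)\ge(\lambda+r)^{-1}>1.\tag{2.6}$$
Choose an integer $h$ with $(\lambda+r)^{-h}>e^t$. Define
$$t_0=t,\qquad t_{i+1}=8(2t_i+2)+c_1,\qquad \rho=2t_h+3+\log(1/r).$$

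By (∗), there are $N_0\ge1$ and an $(N_0,t)$-tame $A$ with $|A(\lambda)|\le e^{-\rho N_0}$. We take $N_0$ so large that (∗) applies with $R=(3h+1)\rho$ to all $N\ge N_0$. Since $\lambda$ is transcendental, $A(\lambda)\ne0$. Hence there is $N\ge N_0$ with
$$e^{-2\rho N}\le|A(\lambda)|\le e^{-\rho N}.$$
Choose an $(N,t)$-tame $B_0$ with $|B_0(\lambda)|\le e^{-(3h+1)\rho N}$. For $0\le i<h$ put
$$G_i=\gcd(A,B_i),\qquad B_{i+1}=B_i/G_i .$$
By Lemmas 8 and 9, $B_i$ is $(N,t_i)$-tame.

Since $|(A/G_i)(\lambda)|\le2^Ne^t\le e^{\rho N}$, we have $|G_i(\lambda)|\ge e^{-3\rho N}$. It follows that $|B_i(\lambda)|\le e^{-\rho N}$ for all $i\le h$. Lemma 8 then gives
$$|G_i(\lambda)|\le e^{(2t_i+2-\rho)N}<r^N .$$
The product $G_0\cdots G_{h-1}$ divides $B_0$. By (2.6), $e^t\ge M(B_0)\ge(\lambda+r)^{-h}$, contrary to the choice of $h$. ∎

## 3. A flattening lemma

We show that a measure which branches at most scales has few large Fourier coefficients. Results of this kind appear in [RoS] and [Kh]. We give a direct proof of the form we need. The idea of applying the Berry–Esseen theorem to a high convolution power comes from [Ho].

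Fix an integer $b\ge2$. Divide $U=[-\frac12,\frac12)$ into $b^j$ equal half-open intervals, the *cells of level $j$*, and let $Q_j(x)$ be the one containing $x$. Each cell has $b$ children.

Let $\mu$ be a probability measure on $U$ with positive density. Call $x$ *heavy at level $j$* if $Q_{j+1}(x)$ is the child of $Q_j(x)$ of largest $\mu$-measure, with ties broken to the left. Let $E(\mu,\kappa,\ell)$ be the set of points that are heavy at $\kappa\ell$ or more of the levels $0,\dots,\ell-1$. Write $\widehat\mu(\xi)=\int e(\xi x)\,d\mu(x)$.

**Lemma 10.** *Given $b\ge2$, $\kappa\in(0,\frac1{10})$, $\gamma>0$ and $C_0\ge1$, there are $c>0$ and $\ell_0$ such that the following holds for $\ell\ge\ell_0$. Suppose that the density of $\mu$ varies by a factor at most $C_0$ on each cell of level $\ell$, and that $\mu(E(\mu,\kappa,\ell))\le e^{-\gamma\ell}$. Then*
$$\{\xi\in\mathbb R:|\widehat\mu(\xi)|>e^{-c\ell}\}$$
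*can be covered by at most $b^{13\kappa\ell}$ intervals of length $2$.*

*Proof.* **Step 1: most cells branch.** Call a cell *lumpy* if one of its children has at least a quarter of its mass. Let $\pi_j(x)$ be the relative mass of the heaviest child of $Q_j(x)$. The sums of $1_{\{x\text{ heavy at }j\}}-\pi_j(x)$ form a martingale with increments bounded by $1$.

If $x\notin E(\mu,\kappa,\ell)$ and at least $5\kappa\ell$ of the cells $Q_j(x)$, $j<\ell$, are lumpy, this martingale ends below $-\kappa\ell/4$. By Azuma's inequality, the set $U'$ of points with fewer than $5\kappa\ell$ lumpy cells therefore satisfies
$$\mu(U\setminus U')\le2e^{-\gamma'\ell},\qquad\gamma'=\min\{\gamma,\kappa^2/32\}.$$

Let $p$ be a large integer, to be chosen in terms of $b$ and $\kappa$, and put $N=b^{2p}$. Let $X_1,\dots,X_N$ be independent with law $\mu$, and let $\mathcal G$ be the event that they all lie in $U'$. Call a level $j$ *good* if at least $N/2$ of the cells $Q_j(X_i)$ are not lumpy.

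On $\mathcal G$, at least $(1-10\kappa)\ell$ of the levels $j<\ell$ are good. So $\mathcal G\subset\bigcup_{r=0}^{p-1}\mathcal G_r$, where $\mathcal G_r$ is the event that at least $(1-10\kappa)\ell/p$ levels $j<\ell$ with $j\equiv r\pmod p$ are good.

**Step 2: a supermartingale.** Let $\mathcal F_j$ be generated by the cells $Q_j(X_i)$, $i\le N$. Put $Y=\sum_iX_i$ and $Y_j=\mathbb E[Y\mid\mathcal F_j]$. Fix $z\in\mathbb R$ and define
$$\omega_j=\exp\big(-b^{j-p}|Y_j-z|\big).$$
Write $\Delta=b^{j-p}(Y_{j+p}-Y_j)$ and $w=b^{j-p}(z-Y_j)$. Then
$$\omega_{j+p}=e^{-b^p|\Delta-w|}\le\omega_j\,e^{|\Delta|}V,\qquad V=e^{-(b^p-1)|\Delta-w|}\le1 .$$
Given $\mathcal F_j$, the variable $\Delta$ is a sum of $N$ independent centred variables, each confined to an interval of length $b^{-p}$. Hoeffding's lemma gives $\mathbb E[e^{s|\Delta|}\mid\mathcal F_j]\le2e^{s^2/8}$.

Suppose $Q_j(X_i)$ is not lumpy. An open interval of length $b^{-j-1}$ meets at most two of its children, and $\mathbb E[X_i\mid\mathcal F_{j+p}]$ lies in $Q_{j+1}(X_i)$. So the $i$-th summand of $\Delta$ has absolute value at least $b^{-p-1}/2$ with conditional probability at least $1/2$.

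At a good level, $\Delta$ therefore has conditional variance at least $1/(16b^2)$. By the Berry–Esseen theorem, it lies in any given interval of length $b^{-p}$ with conditional probability $O_b(b^{-p})$. Hence $\mathbb E[V\mid\mathcal F_j]=O_b(b^{-p})$ at good levels.

Hölder's inequality with exponents $1/\kappa$ and $1/(1-\kappa)$, together with $V\le1$, now gives
$$\mathbb E[\omega_{j+p}\mid\mathcal F_j]\le C_1\,b^{-(1-\kappa)p\,1_{\{j\text{ good}\}}}\,\omega_j ,$$
where $C_1$ depends only on $b$ and $\kappa$. Fix $p$ with $C_1\le b^{\kappa p}$. Let $j_r\in[\ell,\ell+p)$ be congruent to $r$ modulo $p$. Iterating the last inequality along $j=r,r+p,\dots,j_r-p$ yields
$$\mathbb E[\omega_{j_r}1_{\mathcal G_r}]\le b^{\kappa(\ell+p)-(1-\kappa)(1-10\kappa)\ell}\le b^{\,p-(1-12\kappa)\ell}.$$

**Step 3: a density bound.** Given $\mathcal F_{j_r}$, the sum $Y$ has a density bounded by $C_0b^{j_r}$ and supported within $Nb^{-j_r}$ of $Y_{j_r}$. Its value at $z$ is thus at most $C_0b^{j_r}e^{b^p}\omega_{j_r}$. Summing over $r$, we see that the measure $\mathbb P(\{Y\in\cdot\}\cap\mathcal G)$ has a density $\psi\le C_2b^{12\kappa\ell}$, with $C_2$ independent of $\ell$ and $\mu$. In particular $\|\psi\|_2^2\le C_2b^{12\kappa\ell}$.

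Choose $c>0$ with $cN<\gamma'$ and $2cN<\kappa\log b$. We have
$$|\widehat\mu(\xi)|^N\le|\widehat\psi(\xi)|+2Ne^{-\gamma'\ell}.$$
So for large $\ell$, the inequality $|\widehat\mu(\xi)|>e^{-c\ell}$ implies $|\widehat\psi(\xi)|\ge\frac12e^{-cN\ell}$.

Let $\Xi$ be a $1$-separated set of such frequencies. The function $\psi$ is supported in an interval of length $N$, so the large sieve inequality [MV] gives $\sum_{\xi\in\Xi}|\widehat\psi(\xi)|^2\le(N+1)\|\psi\|_2^2$. Hence $|\Xi|\le b^{13\kappa\ell}$ for large $\ell$. Take $\Xi$ maximal. ∎

## 4. Proof of Theorem 3

We first reduce to the case where
$$g\text{ is a strictly positive trigonometric polynomial},\qquad\int g=1,\qquad\max g<\eta.\tag{4.1}$$
Given a general $g$, choose $s\in[0,\max g]$ so that $g_1=\max\{g,s\}$ has integral $\max\{\int g,\eta^{-1}\max g\}$. For small $\varepsilon>0$, a trigonometric polynomial $g_2$ sufficiently close to $g_1+\varepsilon$ satisfies $g_2>g$, $\int g_2<A$ and $\max g_2<\eta\int g_2$. After normalising $g_2$, it suffices to prove the theorem under (4.1), for every $A>1$.

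### 4.1 The geometric model

For $y\in\mathbb T^n$ put
$$W_n(x,y)=\prod_{k=0}^{n-1}g(\eta^kx+y_k),\qquad Z_n(y)=\int_UW_n(x,y)\,dx .$$
Let $\mu_y$ be the probability measure on $U$ with density $W_n(\cdot,y)/Z_n(y)$. Norms $\|\cdot\|_q$ are taken with respect to Haar measure in the phases. Our goal is to prove that $\|Z_n\|_\infty=e^{o(n)}$.

Since $\log g$ is Lipschitz, there is $C_0=C_0(g,\eta)$ such that
$$W_n(x,y)\le C_0W_n(x',y)\qquad\text{whenever }|x-x'|\le\eta^{1-n}.\tag{4.2}$$
Let $y'\in\mathbb T^m$ and $v=(1,\eta,\dots,\eta^{m-1})$. Then
$$Z_m(y'+\eta^nxv)=\eta^n\int_{|x'-x|\le\eta^{-n}/2}W_m(\eta^nx',y')\,dx' .$$
Integrate this against $W_n(x,y)\,dx$ over $U$. For each $x'\in U$, the admissible $x\in U$ form an interval of length at least $\eta^{-n}/2$. Fubini's theorem and (4.2) give
$$Z_{n+m}(y,y')\le2C_0\,Z_n(y)\int Z_m(y'+\eta^nxv)\,d\mu_y(x).\tag{4.3}$$
By Minkowski's inequality, $\|Z_{n+m}\|_q\le2C_0\|Z_n\|_q\|Z_m\|_q$. Also $\|Z_n\|_q\ge\|Z_n\|_1=1$. So for each $q\ge1$ there is $\tau_q\ge0$ with
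$$\|Z_n\|_q=\eta^{\tau_qn+o(n)},$$
and $\tau_1=0$.

### 4.2 The relevant measures branch

This is where the hypothesis $\max g<\eta$ enters.

**Lemma 11.** *Let $q>1$ and $\kappa>0$. There are an integer $b\ge2$ and $\gamma>0$ such that, for all $\ell\ge1$ and $n=\lceil\ell\log_\eta b\rceil$,*
$$\big\|Z_n(y)\,\mu_y(E(\mu_y,\kappa,\ell))\big\|_q\le\eta^{\tau_qn}e^{-2\gamma\ell}.$$

*Proof.* Partition $\{0,\dots,n-1\}$ into the blocks $K_j=\{k:b^j\le\eta^k<b^{j+1}\}$, $0\le j<\ell$. Each has $\log_\eta b+O(1)$ elements. For a cell $Q'$ of level $j+1$ put
$$w(Q')=\frac1b\,\sup_{x\in Q'}\prod_{k\in K_j}g(\eta^kx+y_k).$$
As in (4.2), the product varies on $Q'$ by a factor bounded independently of $b$ and $j$.

Let $Q$ be a cell of level $j$, and let $Q'$ run over its children. Then $\sum_{Q'}w(Q')$ is at most a constant times the mean of the block product over $Q$. After rescaling $x$ by $\eta^{\min K_j}$, that mean is bounded by a sum of $\lceil\eta\rceil$ translates of $Z_{|K_j|}$. So, uniformly in $Q$,
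$$\Big\|\sum_{Q'}w(Q')\Big\|_q\le b^{\tau_q+o(1)}\qquad(b\to\infty).$$
Since $\int g^q\le(\max g)^{q-1}$, we also have
$$\sum_{Q'}\|w(Q')\|_q^q\le C\,b^{1-q}(\max g)^{(q-1)\log_\eta b},$$
with $C$ independent of $b$. As $\max g<\eta$, the right side decays like a power of $b$. Hence there is $\sigma>0$ such that, for all sufficiently large $b$,
$$\Big\|\sum_{Q'}w(Q')\Big\|_q\le\tfrac12b^{\tau_q+\sigma\kappa/2},\qquad\Big(\sum_{Q'}\|w(Q')\|_q^q\Big)^{1/q}\le\tfrac12b^{-\sigma}.\tag{4.4}$$
Fix such a $b$.

Let $\mathcal J\subset\{0,\dots,\ell-1\}$. Put $V(Q)=1$ for cells of level $\ell$. For a cell $Q$ of level $j<\ell$, define recursively
$$V(Q)=\begin{cases}\max_{Q'}w(Q')V(Q'),&j\in\mathcal J,\\[2pt] \sum_{Q'}w(Q')V(Q'),&j\notin\mathcal J.\end{cases}$$
The integral of $W_n$ over a cell of level $\ell$ is at most the product of the weights $w$ along its chain of ancestors. Therefore
$$Z_n(y)\,\mu_y\{x:x\text{ is heavy at every level in }\mathcal J\}\le V(U).$$

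In the recursion, the family $(w(Q'))$ is independent of the family $(V(Q'))$, since they depend on disjoint sets of phases. For $j\notin\mathcal J$, condition on the weights and apply Minkowski's inequality. For $j\in\mathcal J$, bound the $q$-th power of the maximum by the sum of the $q$-th powers. By (4.4) and induction,
$$\|V(U)\|_q\le2^{-\ell}\,b^{(\tau_q+\sigma\kappa/2)\ell-\sigma|\mathcal J|}.$$
Summing over the at most $2^\ell$ sets with $|\mathcal J|\ge\kappa\ell$ gives the bound $b^{\tau_q\ell}b^{-\sigma\kappa\ell/2}$. Since $b^\ell\le\eta^n$, the lemma follows. ∎

### 4.3 Doubling the exponent

**Proposition 12.** *Under (4.1), $\|Z_n\|_\infty=e^{o(n)}$.*

*Proof.* We show by induction that $\tau_q=0$ for $q=2,4,8,\dots$. Suppose that $\tau_{q/2}=0$ but $\tau=\tau_q>0$.

The function $F=Z_m^{q/2}$ is a trigonometric polynomial on $\mathbb T^m$, of degree at most $\frac q2\deg g$ in each variable. It satisfies
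$$\|F\|_2^2=\|Z_m\|_q^q,\qquad|\widehat F(d)|\le\|F\|_1=e^{o(m)}.$$
By (4.3), Jensen's inequality and Parseval's identity in $y'$,
$$\|Z_{n+m}\|_q^q\le(2C_0)^q\int_{\mathbb T^n}Z_n(y)^q\sum_{d\in\mathbb Z^m}|\widehat F(d)|^2\,|\widehat{\mu_y}(\eta^n\,d\cdot v)|^2\,dy.\tag{4.5}$$

If $d$ and $d'$ are frequencies of $F$, then $(d-d')\cdot v=\eta^{m-1}P(1/\eta)$ for a polynomial $P\in\mathcal P_{m,\,q\deg g}$ that determines $d-d'$. Theorem 4 therefore gives $R\ge1$ and an infinite set $\mathcal M$ with the following property. For $m\in\mathcal M$ and $n\ge Rm$, every interval of length $2$ contains $\eta^n\,d\cdot v$ for at most $\eta^{\tau m/2}$ frequencies $d$ of $F$.

Choose $\kappa\in(0,\frac1{10})$ with $13\kappa R\le\tau/2$. Then take $b$ and $\gamma$ from Lemma 11, and $c$ from Lemma 10. For large $m\in\mathcal M$, let $\ell$ be minimal such that $n=\lceil\ell\log_\eta b\rceil\ge Rm$. Thus $n=Rm+O(1)$ and $\ell\asymp m$.

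Call $y$ *regular* if $\mu_y(E(\mu_y,\kappa,\ell))\le e^{-\gamma\ell}$. By Lemma 11, the integral of $Z_n^q$ over the irregular $y$ is at most $\eta^{q\tau n}e^{-q\gamma\ell}$. For these $y$ we bound the sum in (4.5) by $\|Z_m\|_q^q$.

For regular $y$, Lemma 10 applies to $\mu_y$ by (4.2). Hence $|\widehat{\mu_y}(\eta^nd\cdot v)|\le e^{-c\ell}$ for all frequencies $d$ of $F$ with at most $b^{13\kappa\ell}\eta^{\tau m/2}=O(\eta^{\tau m})$ exceptions. The sum in (4.5) is then at most
$$e^{-2c\ell}\|Z_m\|_q^q+\eta^{\tau m+o(m)}.$$

Dividing (4.5) by $\eta^{q\tau(n+m)}$, we obtain
$$1\le e^{o(m)}\big(e^{-q\gamma\ell}+e^{-2c\ell}+\eta^{-(q-1)\tau m}\big)$$
as $m\to\infty$ in $\mathcal M$. This is impossible, so $\tau_q=0$.

Finally, $|\log Z_n(y)-\log Z_n(y')|\le C\sum_k|y_k-y'_k|$, where $C$ is the Lipschitz constant of $\log g$. Integrating over a cube around a maximum point gives
$$\|Z_n\|_q\ge(2\varepsilon)^{n/q}e^{-C\varepsilon n}\|Z_n\|_\infty\qquad(0<\varepsilon<\tfrac12).$$
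Take $n$-th roots, and let $n\to\infty$, then $q\to\infty$ through powers of $2$, then $\varepsilon\to0$. ∎

### 4.4 General sequences

Let $A>1$, and let $L$ be a large integer. There is $k_*$ such that every $k\ge k_*$ satisfies $a_k=\max_{i\le k}a_i$ and
$$\prod_{i=0}^{L-1}g\Big(\frac{a_{k+i}}{a_k}u+y_i\Big)\le2W_L(u,y)\qquad(u\in U,\ y\in\mathbb T^L).$$
For such $k$, the product of the $L$ factors with indices $k,\dots,k+L-1$ has mean at most $2\|Z_L\|_\infty$ on every interval of length $1/a_k$.

Since $\sum_{i<k}a_i=O(a_k)$, any product of factors with indices below $k$ varies on such an interval by a factor at most $C$, with $C$ independent of $L$. If $k\ge\max\{m,k_*\}$, then $J$ can be covered, with multiplicity at most $2$, by subintervals of length $1/a_k$. So appending these $L$ factors multiplies the integral over $J$ by at most $4C\|Z_L\|_\infty$.

By Proposition 12, we can fix $L$ with $4C\|Z_L\|_\infty\le A^L$. Apply this bound to successive blocks of $L$ factors. At most $k_*+L$ factors are left over, and we bound each by $\max g$. This proves Theorem 3. ∎

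## 5. Large deviations

### Proof of Theorem 2

Part (a) is Theorem 3 with $g=e^{\theta f}$.

In (b), the function $e^{\theta f}$ has nonnegative summable Fourier coefficients. Keeping only the constant term of each factor gives $\Lambda_{f,n}(\theta)\ge\Lambda_f(\theta)$. Moreover $\max f=f(0)$. Integrating over $|x|\le\varepsilon/a_n$ and letting $\varepsilon\to0$ gives $\liminf\Lambda_{f,n}(\theta)\ge\theta f(0)-\log\eta$.

For (c) we allow complex $\theta$. Let $c_j(\theta)$ be the Fourier coefficients of $e^{\theta f}$, and put
$$g_\theta(x)=\sum_{j\in\mathbb Z}\max\{|c_j(\theta)|,|c_{-j}(\theta)|\}\,e(jx).$$
This function is real. It depends continuously on $\theta$ in the uniform norm, because absolutely convergent Fourier series form a Banach algebra. Expanding in Fourier series, we have
$$\Big|\int_{\mathbb T}\prod_{k\le n}e^{\theta f(a_kx)}dx\Big|\le\int_{\mathbb T}\prod_{k\le n}g_\theta(a_kx)\,dx .$$
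Let $\Omega$ be the connected component containing $0$ of the open set
$$\{\theta\in\mathbb C:\ \min g_\theta>0,\ \ \max g_\theta<\eta\,|c_0(\theta)|\}.$$
On $\Omega$, the functions
$$u_n(\theta)=\frac1n\log\Big|\int_{\mathbb T}\prod_{k\le n}e^{\theta f(a_kx)}dx\Big|-\log|c_0(\theta)|$$
are subharmonic and locally uniformly bounded above. They satisfy $u_n(0)=0$, and $\limsup u_n\le0$ everywhere by Theorem 3. We claim that
$$u_n(\theta)\to0\qquad\text{for every real }\theta\in\Omega.\tag{5.1}$$

Suppose instead that $u_n(\theta_1)\le-2\varepsilon<0$ along a subsequence, for some real $\theta_1\in\Omega$. The modulus of the integrand at $\theta$ is at most $e^{n|\theta-\theta_1|\|f\|_\infty}$ times the positive integrand at $\theta_1$. So along this subsequence, $u_n\le-\varepsilon$ on a fixed disc around $\theta_1$.

By the compactness theorem for subharmonic functions [Hö, Theorem 4.1.9], a further subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $u$. Along it, $\limsup u_n\le u$ everywhere, with equality almost everywhere. Thus $u\le0$ and $u(0)\ge0$. The maximum principle forces $u\equiv0$, contradicting the bound on the disc. This proves (5.1) and hence (c). ∎

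### Proof of Theorem 1

**(i)** For $\theta\ge0$, apply Theorem 2(b). For $f(x)=\cos2\pi x$ and real $\theta$, we have $g_\theta(x)=e^{|\theta|\cos2\pi x}$. Hence $\Omega\supset(-\theta_c,\theta_c)$, and (5.1) covers $-\theta_c<\theta<0$. The endpoint follows because all the functions $\Lambda_{f,n}$ are $1$-Lipschitz.

**(ii)** The Legendre transform of $\max\{\Lambda(\theta),|\theta|-\log\eta\}$ is $I_\eta$. So the upper bound follows from Theorem 2(a) and Chernoff's inequality.

For the lower bound we use the usual tilting step of the Gärtner–Ellis theorem [DZ, §2.3]. Suppose that $\frac1n\log\int e^{\theta S_n}d\mathbb Q_n\to\Psi(\theta)$ near $\theta_0$, for some probability measures $\mathbb Q_n$, and that $t=\Psi'(\theta_0)$ exists. Then $S_n/n$ concentrates at $t$ under the measures tilted by $e^{\theta_0S_n}$. Consequently, for every $\varepsilon>0$,
$$\liminf_n\frac1n\log\mathbb Q_n(|S_n/n-t|<\varepsilon)\ge\Psi(\theta_0)-\theta_0t.\tag{5.2}$$
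With $\mathbb Q_n=\mathbb P$, part (i) gives the lower bound at every $t\in(-t_c,t_c)$.

For the affine part, fix $\alpha\in(0,1)$ and put $m=\lfloor\alpha n\rfloor$. Let $\mathbb Q_n$ have density $a_m(1-a_m|x|)_+$ on $[-\frac12,\frac12]$. Then $\mathbb P\ge\mathbb Q_n/a_m$, and $S_m=m+O(1)$ on the support of $\mathbb Q_n$. For $0<\theta<\theta_c$,
$$e^{(n-m)\Lambda(\theta)}\le\int e^{\theta(S_n-S_m)}d\mathbb Q_n\le e^{(n-m)\Lambda(\theta)+o(n)}.$$
The first inequality holds because $\mathbb Q_n$ and $e^{\theta\cos2\pi x}$ have nonnegative Fourier coefficients. The second is Theorem 3 on $J=[-1/a_m,1/a_m]$.

Thus (5.2) applies with $\Psi(\theta)=\alpha\theta+(1-\alpha)\Lambda(\theta)$. For every $s\in(0,t_c)$ it gives
$$\liminf_n\frac1n\log\mathbb P\big(|S_n/n-\alpha-(1-\alpha)s|<\varepsilon\big)\ge-\alpha\log\eta-(1-\alpha)\widetilde I(s).$$
As $s\uparrow t_c$, the right side tends to $-I_\eta(\alpha+(1-\alpha)t_c)$. This proves the lower bound at every point of $(t_c,1)$. The points $\pm t_c$ and $1$ follow from the continuity of $I_\eta$ on $[-1,1]$.

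**(iii)** If all $a_k$ are odd, then $S_n(x+\frac12)=-S_n(x)$, and (ii) gives the full LDP.

For the second assertion, let $N_k=\lceil\eta^k/k\rceil$. Choose the $a_k$ independently, with $a_k$ uniform on the $N_k$ consecutive integers starting at $\lceil\eta^k\rceil$. Then $a_k\sim\eta^k$ and $a_k\le3\eta^k$. Write $\mathbf E$ for expectation over this choice, and $\|x\|$ for the distance from $x$ to $\mathbb Z$. Summing a geometric series gives
$$|\mathbf E\,e(a_kx)|\le\frac1{2N_k\|x\|}.\tag{5.3}$$

Fix $\theta>0$, and put
$$\varphi_k(x)=\mathbf Ee^{-\theta\cos2\pi a_kx},\qquad\beta=\cosh\theta+\tfrac12\sinh\theta<e^\theta.$$
By convexity, $e^{-\theta u}\le\cosh\theta-u\sinh\theta$ for $|u|\le1$. So (5.3) gives $\varphi_k(x)\le\beta$ when $\|x\|\ge k\eta^{-k}$. Also $\varphi_k(x)\le1\le\beta$ when $\|x\|\le\eta^{-k}/12$. For each $x$, we therefore have $\varphi_k(x)\le\beta$ for all but $O(\log n)$ indices $k\le n$.

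Let $\varepsilon>0$, let $H$ be a large integer, and put
$$B_k=\{x:\|jx\|<H/N_k\text{ for some }1\le j\le H\}.$$
Then $\mathbb P(B_k)\le2H^2k\eta^{-k}$. By (5.3) and the absolutely convergent Fourier expansion of $e^{-\theta\cos2\pi x}$, we can choose $H$ so that $\varphi_k\le e^{\Lambda(\theta)+\varepsilon}$ outside $B_k$, for all $k$.

Split $\mathbb T$ according to the largest $m\le n$ with $x\in B_m$, taking $m=0$ if there is none. This gives
$$\mathbf E\int_{\mathbb T}e^{-\theta S_n}=\int_{\mathbb T}\prod_{k\le n}\varphi_k\le n^{O(1)}\sum_{m=0}^n(\beta/\eta)^m\,e^{(\Lambda(\theta)+\varepsilon)(n-m)}.$$
At $\theta=\theta_c$ we have $\beta/\eta<e^{\theta_c}/\eta=e^{\Lambda(\theta_c)}$. So $\beta/\eta<e^{\Lambda(\theta)}$ on some interval $(\theta_c,\theta_1)$. By Markov's inequality and the Borel–Cantelli lemma, almost every sequence satisfies
$$\limsup_n\frac1n\log\int_{\mathbb T}e^{-\theta S_n}\le\Lambda(\theta)\qquad\text{for all rational }\theta\in(\theta_c,\theta_1).$$
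For $t\in(t_c,1)$, the function $\theta\mapsto\theta t-\Lambda(\theta)$ equals $I_\eta(t)$ at $\theta_c$ and has positive derivative there. Chernoff's inequality now gives the strict bound in (iii). ∎

## 6. Proof of Corollary 5

The upper bound for $\dim_q\nu$ is standard. The function $T(q)=(q-1)\dim_q\nu$ is concave. It therefore suffices to prove the lower bound at points $q$ where $T$ is differentiable and $T(q)<q-1$.

Let $\nu_n$ be the law of $\sum_{k<n}\xi_k\lambda^k$, and let $m(n)=\lceil n\log_2(1/\lambda)\rceil$. Shmerkin [Sh, Proposition 5.2] proved, with no separation hypothesis, that for such $q$ and every integer $R\ge1$,
$$\sum_J\nu_n(J)^q=\lambda^{T(q)n+o(n)},$$
where $J$ runs over the dyadic intervals of length $2^{-Rm(n)}$.

Let $\delta>0$. By Theorem 4, there is $R$ such that, for infinitely many $n$, each such $J$ contains the sums of at most $e^{\delta n}$ digit strings. For these $n$, Hölder's inequality gives
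$$\sum_J\nu_n(J)^q\le e^{\delta(q-1)n}\Big(\sum_jp_j^q\Big)^n .$$
Letting $n\to\infty$ and then $\delta\to0$ gives $\lambda^{T(q)}\le\sum_jp_j^q$, which is the required lower bound. ∎

## References

- **[AFHM]** C. Aistleitner, L. Frühwirth, M. Hauke, M. Manskova, *Moment generating functions and moderate deviation principles for lacunary trigonometric sums*, arXiv:2502.20930.
- **[AGKPR]** C. Aistleitner, N. Gantert, Z. Kabluchko, J. Prochno, K. Ramanan, *Large deviation principles for lacunary sums*, Trans. Amer. Math. Soc. 376 (2023); arXiv:2012.05281.
- **[AKP]** C. Aistleitner, Z. Kabluchko, J. Prochno, *Arithmetic sensitivity of cumulant growth in lacunary sums: transcendental versus algebraic ratio limits*, arXiv:2512.15501.
- **[DZ]** A. Dembo, O. Zeitouni, *Large Deviations Techniques and Applications*, 2nd ed., Springer.
- **[FJP]** L. Frühwirth, M. Juhos, J. Prochno, *The large deviation behavior of lacunary sums*, arXiv:2107.12860.
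- **[Ho]** M. Hochman, *On self-similar sets with overlaps and inverse theorems for entropy*, Ann. of Math. 180 (2014).
- **[Hö]** L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.
- **[Kh]** O. Khalil, *Exponential mixing via additive combinatorics*, arXiv:2305.00527.
- **[KL]** B. Klartag, J. Lehec, *Affirmative resolution of Bourgain's slicing problem using Guan's bound*, Geom. Funct. Anal. 35 (2025).
- **[MV]** H. L. Montgomery, R. C. Vaughan, *Hilbert's inequality*, J. London Math. Soc. (2) 8 (1974).
- **[OAI]** OpenAI, *The entropy-rate dimension formula for self-similar measures on the line*, preprint, 2026.
- **[PS]** J. Prochno, M. Strzelecka, *Moderate deviation principles and Mod-Gaussian convergence for lacunary trigonometric sums*, arXiv:2312.09137.
- **[RS]** O. Regev, N. Stephens-Davidowitz, *A reverse Minkowski theorem*, Ann. of Math. 199 (2024); arXiv:1611.05979.
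- **[RoS]** E. Rossi, P. Shmerkin, *On measures that improve $L^q$ dimension under convolution*, Rev. Mat. Iberoam. 36 (2020).
- **[Sh]** P. Shmerkin, *On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions*, Ann. of Math. 189 (2019); arXiv:1609.07802.
- **[Va]** P. Varjú, *On the dimension of Bernoulli convolutions for all transcendental parameters*, Ann. of Math. 189 (2019).
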